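\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fr}{\mathfrak r}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ab}{{\operatorname{ab}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title[$3$-class field towers of every finite length]
{On abelian number fields with $3$-class field towers of every finite length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We exhibit a family of imaginary abelian number fields, ramified only at
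$3$, $7$ and $103$, whose Hilbert $3$-class field towers are finite and
attain every positive integer as their length.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field and $p$ a prime. If the $p$-class field tower of
$F$ is finite, how long can it be? Towers of length $2$ go back to Scholz and
Taussky \cite{ST}. Quadratic fields with towers of length $3$ were found by
Bush \cite{Bu} for $p=2$, by Bush and Mayer \cite{BM} for $p=3$, and by Mayer
\cite{Ma} for $p=5$. Ozaki \cite{Oz2} proved that every finite $p$-group is
the Galois group of the tower of some number field. His fields arise from
repeated use of Chebotarev's theorem, and the construction does not make them
abelian, or even normal, over $\Q$. Bartholdi and Bush \cite{BB} proposed a
sequence of $3$-groups of unbounded derived length, related to
$\mathrm{SL}_2(\Z_3)$, as candidates for tower groups of imaginary quadratic
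fields, and realized the first of them. As far as we know, it has remained
open for every $p$ whether the finite $p$-class field towers of abelian number
fields have bounded length. We show that for $p=3$ they do not, even if only
cyclic fields are admitted. Our method does not decide the question for
quadratic fields.

The fields we use are the layers of a cyclotomic $\Z_3$-extension. Class field
towers along $\Z_p$-extensions were studied by Ozaki \cite{Oz1}; examples with
abelian or metabelian limit group are due to Okano \cite{Ok}, Mizusawa and
Ozaki \cite{MO}, and Mizusawa \cite{Mi}. In our case the limit group is
$3$-adic analytic and not solvable.

Write $\Cl_3(F)$ for the $3$-class group of $F$ and $F^1$ for its Hilbert
$3$-class field, and put $F^0=F$, $F^{m+1}=(F^m)^1$ and
$F^\infty=\bigcup F^m$. The length of the tower is the least $m$ with
$F^m=F^\infty$. Subgroups of profinite groups are understood to be closed, $G'$
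is the commutator subgroup of $G$, and $v_3$ is the $3$-adic valuation. We write
$(g,h)=ghg^{-1}h^{-1}$ in groups and $[y,z]=yz-zy$ in rings. Finally, define an
increasing sequence $0,1,8,17,40,81,\dots$ by
$$ n_m=\begin{cases}(2^{m+2}-8)/3 & \text{for odd } m\ge1,\\
                    (2^{m+2}-13)/3 & \text{for even } m\ge2.\end{cases} $$

\begin{thm}\label{main}
For $n\ge0$ let
$$ K_n=\Q\Big(\sqrt{-103},\ \cos\frac{2\pi}{7},\ \cos\frac{2\pi}{3^{n+1}}\Big). $$
The $3$-class field tower of $K_n$ is finite, and its length is the least
$m\ge1$ with $n\le n_m$. In particular, every positive integer is the length
of the $3$-class field tower of an abelian number field.

More precisely, there is a uniform pro-$3$ group $U$, open in the norm one
group of a quaternion algebra over $\Q_3$, such that for all $n\ge1$
$$ \Cl_3(K_n)\simeq(3^{n+2},3^{n+2}),\qquad
   \Gal(K_n^\infty/K_n^1)\simeq U/U^{3^n},\qquad
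   (K_n^\infty:K_n)=3^{5n+4}. $$
\end{thm}

The proof attaches a power series $\eta\in\Z_3[[t]]$ to the relations of the
limit group. Two relative class numbers give the valuation of $\eta(-3)$, and
a unit of a cubic field gives that of $\eta(0)$. It follows that $\eta$ has a
simple zero different from $0$ and $-3$. This zero produces the quaternion
algebra, and the reduction of $\eta$ modulo $3$ bounds the limit group from
above. No machine computation is needed.

\section{Preliminary Results on Number Fields and Pro-$3$ Groups}

Put $k=\Q(\sqrt{-103}\,)$ and $K=K_0$. Let $\Q_\infty$ be the cyclotomic
$\Z_3$-extension of $\Q$, and write $F_\infty=F\Q_\infty$; thus
$K_\infty=\bigcup K_n$. The field $k$ has class number $5$ and unit group
$\{\pm1\}$. The prime $3$ is inert in $K/\Q$ and totally ramified in
$K_\infty/K$. The prime $7$ splits in $k$, and it is inert in $\Q_\infty$
because $7\not\equiv\pm1\bmod 9$. Let $\omega$ be a primitive cube root of
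unity and put $\OO=\Z_3[\omega]$.

\begin{lem}\label{Lh}
The relative class numbers of $K_0$ and $K_1$ satisfy
$v_3(h^-(K_0))=1$ and $v_3(h^-(K_1))=6$.
\end{lem}

\begin{proof}
Let $\chi$ be the Legendre symbol modulo $103$, and let $\psi$ and $\theta$ be
the cubic characters modulo $7$ and $9$ with $\psi(3)=\theta(4)=\omega$. The odd
characters of $K_0$ and $K_1$ are the $\chi\vartheta$ with
$\vartheta\in\la\psi\ra$ and $\vartheta\in\la\psi,\theta\ra$, respectively. By
the class number formula \cite[Thm.~4.17]{Wa}, $h^-$ is the product of the
corresponding Bernoulli numbers $B_{1,\chi\vartheta}$, up to sign and a power
of $2$. We have $B_{1,\chi}=-5$.

Let $\vartheta\ne1$ have conductor $q$, and put
$S(y)=\sum_{0<d<y}\chi(d)$. The integers in $[0,103q)$ are the numbers
$qd-103l$ with $0\le d<103$ and $0\le l<q$, increased by $103q$ if they are
negative. Inserting this into the definition of $B_{1,\chi\vartheta}$, and
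using $S(103-y)=S(y)$ for $y\notin\Z$, we get
$$ B_{1,\chi\vartheta}=2\chi(q)\vartheta(103)\,\Sigma(\vartheta),\qquad
   \Sigma(\vartheta)=\sum_{0<l<q/2}\vartheta(l)\,S(103l/q). $$
The quadratic residues modulo $103$ below $52$ are
\begin{gather*}
1,2,4,7,8,9,13,14,15,16,17,18,19,23,\\
25,26,28,29,30,32,33,34,36,38,41,46,49,50.
\end{gather*}
For $q=7$ and $l=1,2,3$ the values of $S(103l/q)$ are $2,7,6$. For $q=9$ and
$l=1,2,4$ they are $1,4,5$. For $q=63$ they are listed in Table \ref{T1}.

\begin{table}[h]
\caption{}\label{T1}
\begin{center}
\begin{tabular}{|c||c|c|c|c|c|c|c|c|c|}\hline
$l$ & 1&2&4&5&8&10&11&13&16\\ \hline
$S(103l/63)$ & 1&1&0&2&1&4&5&5&6\\ \hline\hline
$l$ & 17&19&20&22&23&25&26&29&31\\ \hline
$S(103l/63)$ & 5&7&8&9&9&8&8&5&6\\ \hline
\end{tabular}
\end{center}
\end{table}

This gives
\begin{align*}
\Sigma(\psi)&=2+6\omega+7\omega^2, &
\Sigma(\psi\theta)&=26+30\omega+34\omega^2,\\
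\Sigma(\theta)&=1+5\omega+4\omega^2, &
\Sigma(\psi\theta^2)&=15+33\omega+42\omega^2.
\end{align*}
The norms of $\Sigma(\psi)$, $\Sigma(\theta)$, $\Sigma(\psi\theta)$ and
$\Sigma(\psi\theta^2)$ are $21$, $13$, $48$ and $567=3^4\cdot7$. The other four
nontrivial $\vartheta$ are the complex conjugates of these, so the two
valuations are $1$ and $1+0+1+4$.
\end{proof}

\begin{lem}\label{Lu}
Let $L=k(\eps)$, where $\eps^3+8\eps^2+19\eps-1=0$. Then $L/\Q$ is normal with
group $S_3$, and $L/k$ is ramified exactly at the primes above $7$. There are
three primes $w\mid 3$ in $L$. If $E_L$ is the unit group of $L$ and
$$ \ell:E_L\otimes\Z_3\longrightarrow\Z_3^3,\qquad
   \ell=(\ell_w)_w,\quad \ell_w=\tfrac13\log N_{L_w/\Q_3}, $$
then the image of $\ell$ has index $3^5$ in the lattice $Z$ of vectors with
coordinate sum $0$.
\end{lem}

\begin{proof}
The polynomial $f=X^3+8X^2+19X-1$ has discriminant $-7^2\cdot103$, and
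$f(X+2)=X^3+14X^2+63X+77$ is Eisenstein at $7$. This proves the first
assertion, and shows that $\eps\equiv2$ modulo the primes above $7$. Since
$f\equiv(X-1)(X^2+1)\bmod3$, there are three primes $w\mid3$, and each
$L_w/\Q_3$ is unramified of degree $2$.

The module $E_L\otimes\Z_3$ is free of rank $2$ over $\Z_3$ and is killed by
the norm of $L/k$. It is therefore free of rank $1$ over $\OO$, where $\omega$
acts as a generator of $\Gal(L/k)$. Reduction modulo a prime above $7$ is a
$\Gal(L/k)$-invariant map to $\F_7^\times\otimes\Z_3$. It does not kill
$\eps$, because $2$ has order $3$ modulo $7$. Hence $\eps$ generates
$E_L\otimes\Z_3$ over $\OO$.

From $f(1)=27$ and $f'(1)=38$ we see that the root $\eps_0\in\Z_3$ of $f$
satisfies $v_3(\eps_0-1)=3$. The other two roots are conjugate over $\Q_3$
with product $\eps_0^{-1}$. Thus $\ell(\eps)$ is a unit times
$9\cdot(2,-1,-1)$. The cyclic shifts of $(2,-1,-1)$ span a sublattice of index
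$3$ in $Z$, so the index of the image is $3\cdot9^2$.
\end{proof}

Now let $G$ be a finitely generated pro-$3$ group, $I$ the augmentation ideal
of $\F_3[[G]]$, and $D_n(G)=G\cap(1+I^n)$. By the theory of Jennings and Lazard
\cite[Ch.~12]{DDMS}, the map $g\mapsto g-1$ identifies
$\gr G=\bigoplus D_n/D_{n+1}$ with the restricted Lie subalgebra of
$\gr\F_3[[G]]=\bigoplus I^n/I^{n+1}$ generated by $I/I^2$. The next result is
due to Lazard \cite{La}.

\begin{lem}\label{Lg}
If $\dim\F_3[[G]]/I^n=O(n^d)$, then $G$ is $3$-adic analytic of dimension at
most $d$.
\end{lem}

\begin{proof}
If $D_n\ne D_{n+1}$ for all $n$, then by Jennings' formula the Hilbert series
of $\gr\F_3[[G]]$ dominates $\prod(1+T^n)$, whose coefficients grow faster
than any polynomial. So $D_n=D_{n+1}$ for some $n$, and $G$ is analytic
\cite[Thm.~11.4]{DDMS}. Let $V$ be a uniform open normal subgroup of index $e$,
with augmentation ideal $J$. Then $I^e\subseteq J\F_3[[G]]$, whence
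$\dim\F_3[[G]]/I^{en}\ge\dim\F_3[[V]]/J^n$. The bound on the dimension follows,
since $\gr\F_3[[V]]$ is a polynomial ring in $\dim G$ variables
\cite[Thm.~7.24]{DDMS}.
\end{proof}

We also use the following facts. If $\fv$ is a Lie lattice over $\Z_3$ with
$[\fv,\fv]\subseteq3\fv$, then $V=\exp\fv$ is a uniform group,
$V^{3^n}=\exp(3^n\fv)$, and the logarithm identifies the Frattini quotient of
$V$ with $\fv/3\fv$ \cite[Ch.~4 and~9]{DDMS}. Moreover, the exponential maps
the derived series of $\fv$ onto the derived series of $V$ \cite{Go}.

\section{The $3$-class field tower of $K_n$}

Let $\Omega$ be the maximal unramified pro-$3$ extension of $K_\infty$. It is
normal over $\Q$, has no nontrivial unramified $3$-extension, and contains
every $K_n^\infty$. By Abhyankar's lemma it contains $L$. We put
$$ \Gamma=\Gal(\Omega/k),\qquad G=\Gal(\Omega/k_\infty),\qquad
   H=\Gal(\Omega/K_\infty). $$

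\subsection{Generators and Relations}

The decomposition group in $\Gal(\Omega/\Q)$ of a prime above $3$ is a quotient
of $\Gal(\Q_3^{\rm ur}\Q_\infty/\Q_3)$, and so it is abelian. We can write it as
$\la x\ra\times\la\varphi\ra\times\la\sigma\ra$, where $x$ generates the
inertia group, $\varphi\in G$, and $\sigma$ is an involution that is nontrivial
on $k$. The group $\la x\ra$ fixes $K$ and $L$ and maps isomorphically onto
$\Gal(k_\infty/k)$. Since $3$ is inert in $K$, the element $\varphi$ is
nontrivial on $K$.

Let $s_1$ generate the inertia group of a prime above $7$; it has order $3$.
Then $s_2=\sigma s_1\sigma$ generates an inertia group above the other prime of
$k$ dividing $7$. The decomposition group belonging to $s_1$ lies in $\Gamma$,
is abelian because $7\equiv1\bmod3$, and maps onto $\Gal(k_\infty/k)$. Hence it
equals $\la s_1\ra\times\la\gamma^{-1}x\ra$ for some $\gamma\in G$, and we have
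$xs_1x^{-1}=\gamma s_1\gamma^{-1}$.

As $3\nmid h(k)$, the elements $x,s_1,s_2$ generate $\Gamma$. Three generators
are needed, because $K_1L/k$ has group $(3,3,3)$. The group $G$ is the normal
closure of $s_1$ and $s_2$, and $x$ fixes their classes in $G^\ab$. Therefore
$G=\la s_1,s_2\ra$.

Let $P=\la s_1,s_2: s_1^3=s_2^3=1\ra$, as a pro-$3$ group, and let $\sigma$ act
on $P$ by exchanging the generators. Lift $\gamma$ and $\varphi$ to $P$. Since
$\sigma$ has order prime to $3$, we may assume $\sigma(\varphi)=\varphi$. Then
\begin{equation}\label{phi}
\varphi\equiv(s_1s_2)^{\pm1}\bmod P'.
\end{equation}
Define $\alpha:P\to P$ by
$$ \alpha(s_1)=\gamma s_1\gamma^{-1},\qquad
   \alpha(s_2)=\sigma(\gamma)s_2\sigma(\gamma)^{-1}. $$
This map commutes with $\sigma$ and is the identity on $P^\ab$. It is thus an
automorphism generating a pro-$3$ group, and we can form $P\rtimes\la x\ra$ with
$x$ acting by $\alpha$. The element
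$$ r=(x,\varphi)=\alpha(\varphi)\varphi^{-1} $$
lies in $P'$ and is fixed by $\sigma$. We show by the method of Koch
\cite[Ch.~11]{Ko} that it is the only further relation.

\begin{prop}\label{Pp}
Let $R$ be the normal closure of $r$ in $P\rtimes\la x\ra$. Then
$\Gamma\simeq(P/R)\rtimes\la x\ra$ and $G\simeq P/R$.
\end{prop}

\begin{proof}
There is a natural surjection $(P/R)\rtimes\la x\ra\to\Gamma$. If it is not
injective, it factors through a quotient $E$ that is a central extension of
$\Gamma$ by $\Z/3$. Both $E$ and $\Gamma$ have generator rank $3$, so this
$\Z/3$ lies in the Frattini subgroup of $E$.

Let $\pi:\Gal(\overline{k}/k)\to\Gamma$ be the projection. At each place $w$ of
$k$, the restriction of $\pi$ to the local Galois group has a lift $\pi_w$ to
$E$. For $w\nmid21$ we take an unramified lift. At $3$ the restriction factors
through $\Z_3^2$, and we use that $x$ and $\varphi$ commute in $E$. Above $7$
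it factors through $\Z/3\times\Z_3$, and we use that in $E$ the elements $s_1$
and $s_2$ have order $3$ and commute with $\gamma^{-1}x$ and
$\sigma(\gamma)^{-1}x$, respectively. The image of inertia under $\pi_w$ is
$1$, $\la x\ra$ or $\la s_\nu\ra$, and in each case it injects into $\Gamma$.

The obstruction to lifting $\pi$ is therefore a locally trivial class in
$H^2(k,\Z/3)$. It vanishes, as one sees by restricting to $k(\omega)$ and
applying the Hasse principle for the Brauer group. Let $\widetilde\pi$ be a
lift. At $w$ it differs from $\pi_w$ by a character $\delta_w$ with values in
$\Z/3$, and $\delta_w$ is unramified for almost all $w$. The class group and
the unit group of $k$ have order prime to $3$. By class field theory there is
thus a global character with values in $\Z/3$ that agrees with every $\delta_w$
on inertia. After twisting we may assume that $\widetilde\pi=\pi_w$ on all
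inertia groups. Now $\widetilde\pi$ is surjective, and it cuts out an unramified
cubic extension of $\Omega$. This is impossible.
\end{proof}

The kernel $P_1$ of the map $P\to\Z/3$ with $s_1,s_2\mapsto1$ is generated by
$$ h_1=s_1s_2^{-1},\qquad h_2=s_1^{-1}s_2, $$
and its image in $G$ is $H$. Only one prime of $K_n$ ramifies in $\Omega$,
namely the one above $3$. Hence $\Gal(K_n^\infty/K_n)$ is the quotient of
$\Gal(\Omega/K_n)=H\rtimes\la x^{3^n}\ra$ by the normal closure of $x^{3^n}$.
In other words,
\begin{equation}\label{Hn}
\Gal(K_n^\infty/K_n)\simeq H/N_n,
\end{equation}
where $N_n$ is the normal closure in $H$ of $(x^{3^n},h_1)$ and
$(x^{3^n},h_2)$.

\subsection{A Quaternion Order over $\Z_3[[t]]$}

Let $\Lambda=\Z_3[[t]]$ and
$$ A=\Lambda+\Lambda i+\Lambda j+\Lambda ij,\qquad
   i^2=t,\quad j^2=-3-t,\quad ij=-ji. $$
This is a local ring with radical $\fr=(3,i,j)$ and residue field $\F_3$. We have
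\begin{equation}\label{br}
[i,j]=2ij,\qquad [i,ij]=2tj,\qquad [j,ij]=2(3+t)i.
\end{equation}
If $g=g_0+q$ has norm $1$, scalar part $g_0$ and pure part $q$, then
\begin{equation}\label{rot}
gyg^{-1}=y+g_0[q,y]+\tfrac12[q,[q,y]].
\end{equation}
Since $(i\pm j)^2=-3$, the formulas
$$ \rho(s_1)=\tfrac12(-1+i+j),\qquad \rho(s_2)=\tfrac12(-1+i-j) $$
define a homomorphism $\rho$ from $P$ to the elements of norm $1$ in $1+\fr$.
Multiplying out gives
\begin{equation}\label{h}
\rho(h_1)=\tfrac12(-1-t-j+ij),\qquad \rho(h_2)=\tfrac12(-1-t+j+ij).
\end{equation}
The map $\rho$ is $\sigma$-equivariant if $\sigma$ acts $\Lambda$-linearly on
$A$ by $i\mapsto i$, $j\mapsto-j$. The fixed ring of $\sigma$ is $\Z_3[[i]]$.
Since $\rho(s_1s_2)\equiv1+i\bmod 3A+\fr^2$, we get from \eqref{phi} that
\begin{equation}\label{Phi}
\rho(\varphi)=\Phi(i)\quad\text{for some }\Phi\in\Z_3[[T]]
\text{ with }\Phi(0),\Phi'(0)\in\Z_3^\times.
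\end{equation}

By \eqref{br} and \eqref{rot} there are $a,b,c\in\Lambda$ such that
$$ \rho(\gamma)(i+j)\rho(\gamma)^{-1}=ai+(b+ci)j,\qquad
   a\equiv1\bmod(3+t),\quad b\equiv1\bmod t. $$
Squaring yields $a^2t-(3+t)(b^2-c^2t)=-3$. So there is an $\eta\in\Lambda$ with
\begin{equation}\label{eta}
a^2=1+(3+t)\eta,\qquad b^2-c^2t=1+t\eta.
\end{equation}
The substitution
\begin{equation}\label{al}
t\mapsto a^2t,\qquad i\mapsto ai,\qquad j\mapsto(b+ci)j
\end{equation}
respects the relations of $A$. It defines a continuous $\Z_3$-algebra
endomorphism $\alpha_A$ of $A$, and $\rho\circ\alpha=\alpha_A\circ\rho$ holds on
$s_1$ and $s_2$, hence on $P$.

\subsection{The Values $\eta(-3)$ and $\eta(0)$}

\begin{lem}\label{L3}
We have $H^\ab\simeq\Z_3^2$, $\Cl_3(K_0)\simeq\Z/3$, and
$\Cl_3(K_n)\simeq(3^{n+2},3^{n+2})$ for $n\ge1$. Moreover $c\in\Lambda^\times$
and $v_3(\eta(-3))=1$.
\end{lem}

\begin{proof}
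Put $t=-3$. Then $A$ becomes $\OO\oplus\OO j$, with $\omega=\frac12(-1+i)$ and
$j^2=0$. By \eqref{h}, the generators $h_1,h_2$ of $P_1$ map to $1+\omega j$ and
$1-\omega^2j$. Hence $\rho$ identifies $P_1^\ab$ with $1+\OO j\simeq\OO$. On
this group $\sigma$ acts as $-1$, so $r$ has trivial image, and
$H^\ab\simeq\OO$ by Proposition \ref{Pp}. By \eqref{al} and \eqref{eta}, $x$
acts on $H^\ab$ as multiplication by
$$ \lambda=b(-3)+c(-3)i,\qquad\text{where}\quad N\lambda=1-3\eta(-3). $$

According to \eqref{Hn} we have $\Cl_3(K_n)\simeq\OO/(\lambda^{3^n}-1)$. Complex
conjugation acts on this group as $-1$, so its order is the $3$-part of
$h^-(K_n)$. Lemma \ref{Lh} now shows that $\lambda-1$ is a prime element of
$\OO$, and that $\lambda^3=1+27\mu$ with $\mu\in\OO^\times$. This gives the class
groups. As $b(-3)\equiv1\bmod3$, it also shows that $c(-3)$ is a unit. Finally,
the trace of a unit of $\OO$ is a unit of $\Z_3$. Thus $v_3(N\lambda^3-1)=3$,
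and therefore $v_3(N\lambda-1)=2$.
\end{proof}

\begin{lem}\label{L0}
We have $v_3(\eta(0))=2$.
\end{lem}

\begin{proof}
Since $\sigma$ inverts $\Gal(L/k)$, the group $\Gal(\Omega/L_\infty)$ is the
image of the kernel $P_2$ of the map $P\to\Z/3$ with $s_1\mapsto1$ and
$s_2\mapsto-1$. Put $t=0$. Then $A$ becomes $\OO\oplus\OO i$, where now
$\omega=\frac12(-1+j)$ and $i^2=0$. This is the situation of the preceding
proof, with $i$ and $j$ exchanged and $s_2$ replaced by $s_2^{-1}$. So $\rho$
identifies $P_2^\ab$ with $1+\OO i\simeq\OO$. On this group $s_1$ acts as
$\omega^2$ and $\alpha$ acts as $a(0)$. By \eqref{phi} and \eqref{Phi}, the
element $\varphi$ lies in $P_2$ and corresponds to a unit of $\OO$. Hence the
image of $R$ is the ideal $(a(0)-1)=(3\eta(0))$, and
$$ Y:=\Gal(\Omega/L_\infty)^\ab\simeq\OO/(3\eta(0)), $$
with trivial action of $x$.

Let $M$ be the maximal abelian extension of $L$ in $\Omega$, so that
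$\Gal(M/L)=Y\times\la x\ra$. Let $W$ be the subgroup generated by the inertia
groups of the three primes above $3$, that is, by the conjugates of $x$ under
$\la s_1\ra$. For $t=0$ we have $\rho(s_1)=\omega+\frac12i$ and
$\rho(\alpha(s_1))=\omega+\frac12(a(0)-c(0)j)i$. So
$(s_1,x)=s_1\alpha(s_1)^{-1}$ corresponds to a unit times $1-a(0)+c(0)j$. This
is a prime element of $\OO$, because $c$ is a unit. It follows that
$W\cap Y=jY$, a subgroup of index $3$ in $Y$.

On the other hand, $M$ is the maximal abelian pro-$3$ extension of $L$ that is
unramified over $L_\infty$. In terms of the reciprocity map, this condition
says that the local units at $w\nmid3$ act trivially, and that those at
$w\mid3$ act through $\ell_w$, which maps them onto $\Z_3$. Class field theory
thus gives $W\simeq\Z_3^3/\ell(E_L\otimes\Z_3)$, and restriction to $L_\infty$
is the sum of the coordinates. By Lemma \ref{Lu}, $W\cap Y$ has order $3^5$.
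Hence $Y$ has order $3^6$, which is the claim.
\end{proof}

Each of the two lemmas implies $3\mid\eta(0)$, so the unrelated computations
in Lemmas \ref{Lh} and \ref{Lu} check one another. Taken together, the lemmas
show that
\begin{equation}\label{e1}
\eta=\eta_0+\eta_1t+\cdots\quad\text{with}\quad v_3(\eta_0)=2,\quad
v_3(\eta_1)=0.
\end{equation}

\subsection{Proof that $\dim G\le5$}

\begin{prop}\label{Pd}
The group $G$ is $3$-adic analytic of dimension at most $5$. If its dimension
is $5$, then $G'$ is torsion-free.
\end{prop}

\begin{proof}
Let $X_1,X_2$ be the classes of $s_1,s_2$ in $\gr P$, so that $X_1^3=X_2^3=0$.
Put
$$ e=X_1+X_2,\quad f=X_1-X_2,\quad z=[e,f],\quad u=[e,z],\quad v=[f,z],
   \quad y=[e,u]. $$
In characteristic $3$ we have $z=[X_1,X_2]$ and
$(\operatorname{ad}X_\nu)^3=0$, whence $[e\pm f,[e\pm f,z]]=0$. Together with
the Jacobi identity this gives
\begin{equation}\label{lie}
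[e,v]=[f,u]=0,\quad [f,v]=-y,\quad [e,y]=-[z,v],\quad [f,y]=-[z,u].
\end{equation}
The restricted Lie algebra generated by a Lie algebra is spanned by a basis of
the latter and the iterated cubes of the basis elements. Therefore the
components of $\gr P$ of degree $1,\dots,5$ are spanned by
$$ \{e,f\},\quad\{z\},\quad\{u,v\},\quad\{y\},\quad\{[z,u],[z,v]\}. $$
The involution $\sigma$ fixes $e$ and negates $f$. Its fixed space in degrees
$\le5$ is thus spanned by $e$, $v$ and $[z,u]$.

Filter $A/3A$ by the powers of its radical. In the associated graded ring, $i$
and $j$ have degree $1$ and $t$ has degree $2$. The map from $\gr P$ to this
ring induced by $\rho$ sends $e$ to $i$ and $f$ to $j$. By \eqref{br} it sends
$v$ to $i^3$ and $[z,u]$ to $-i^5$. So it is injective on the fixed space of
$\sigma$ in degrees $\le5$.

By \eqref{eta} and \eqref{e1} we have $a\equiv1+\frac12\eta_1i^4\bmod(3,i^6)$.
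Now \eqref{Phi} and \eqref{al} give
$$ \rho(r)=\Phi(ai)/\Phi(i)\equiv1\pm i^5\bmod(3,i^6). $$
The leading term of $r$ in $\gr P$ is fixed by $\sigma$, and we conclude that
it equals $\pm[z,u]$.

From now on we work in $\gr G$, where consequently $[z,u]=0$. Bracketing this
relation with $e$ and $f$ gives $[z,y]=0$ and $[v,u]=0$. Hence
$$ [f,y]=0,\qquad [e,[z,v]]=[u,v]=0,\qquad [f,[z,v]]=-[z,y]=0. $$
In view of \eqref{lie}, the Lie algebra generated by $X_1$ and $X_2$ is
$\F_3X_1+\F_3X_2+\fm$, where $\fm$ is the ideal spanned by the five elements
$z,u,v,y,[z,v]$.

Let $B$ be the subalgebra of $\gr\F_3[[G]]$ generated by $\fm$. It is a graded
quotient of the universal enveloping algebra $\mathcal U(\fm)$. By the
Poincar\'e--Birkhoff--Witt theorem,
$$ \gr\F_3[[G]]=\sum_{0\le\mu,\nu\le2}X_1^\mu X_2^\nu B. $$
Thus $\dim\F_3[[G]]/I^n=O(n^5)$, and Lemma \ref{Lg} proves the first assertion.

The graded ring $\mathcal U(\fm)$ has no zero divisors. If $B$ were a proper
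quotient of it, the bound would therefore improve to $O(n^4)$. So $\dim G=5$
forces $B=\mathcal U(\fm)$. Now let $1\ne g\in G'$. The leading term of $g-1$
lies in $\gr G$ and has degree at least $2$, so it lies in $B$. It is then not
nilpotent, and $g^{3^n}-1=(g-1)^{3^n}\ne0$ for all $n$.
\end{proof}

\subsection{Computation of $\Gal(K_n^\infty/K_n)$}

By \eqref{e1} and Hensel's lemma, $\eta$ has a zero $t_0\in\Z_3$ with
$v_3(t_0)=2$. Put $\cA=A/(t-t_0)$. Since $t_0(3+t_0)\ne0$, this is an order in
a quaternion algebra over $\Q_3$. From now on $\rho$ denotes the induced map
$P\to\cA^\times$.

By \eqref{eta} we have $a(t_0)=1$, and $b(t_0)+c(t_0)i$ has norm $1$. Let $\xi$
be the square root of the latter element in the pro-$3$ group
$1+(3,i)\subset\Z_3[i]^\times$. Then $\xi$ has norm $1$, so
$\xi j\xi^{-1}=\xi^2j$. Thus $\alpha_A$ induces conjugation by $\xi$ on $\cA$.
Since $\xi$ commutes with $\rho(\varphi)$, we get $\rho(r)=1$. By Proposition
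\ref{Pp}, $\rho$ defines a homomorphism
$$ \rho:\Gamma\longrightarrow\cA^\times,\qquad \rho(x)=\xi. $$
The coefficient of $i$ in $\xi$ is a unit, because $c$ is. As $9\mid t_0$,
repeated cubing shows that the coefficient of $i$ in $\xi^{3^n}$ has valuation
$n$.

Let $\fu\subset3\cA$ be the lattice with basis
$$ \beta_1=3i,\qquad\beta_2=3ij,\qquad\beta_3=3t_0j. $$
From \eqref{br} we find
\begin{equation}\label{bu}
[\beta_2,\beta_3]=-6t_0(3+t_0)\beta_1,\qquad[\beta_1,\beta_3]=6t_0\beta_2,
\qquad[\beta_1,\beta_2]=6\beta_3.
\end{equation}
So $U=\exp\fu$ is a uniform group of dimension $3$, open in the group of
quaternions of norm $1$. We write $q_1=\frac12(-j+ij)$ and $q_2=\frac12(j+ij)$
for the pure parts of $\rho(h_1)$ and $\rho(h_2)$.

\begin{lem}\label{Lc}
Let $n\ge0$, and let $g\in1+3^{n+1}i\cA^\times$ have norm $1$. Then the
conjugates of $g$ under $\rho(H)$ generate $U^{3^n}$.
\end{lem}

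\begin{proof}
The pure part of $g$ has the form
$3^n(\kappa_1\beta_1+\kappa_2\beta_2+\kappa_3\beta_3)$, with
$\kappa_\nu\in\Z_3$ and $\kappa_1$ a unit. It equals $\sinh(\log g)$, which is a
multiple of $\log g$ by a unit of $\Z_3$, since $\log g$ is a pure element of
$3\cA$. So $\log g$ has the same form.

By \eqref{br}, the operators $[q_1,\,\cdot\,]$ and $[q_2,\,\cdot\,]$ send
$\beta_1$ to $\beta_2-\beta_3$ and $-\beta_2-\beta_3$, and they send $\beta_2$
and $\beta_3$ into $3\fu$. The scalar part of $\rho(h_\nu)$ is a unit. Now
\eqref{rot} shows that $\rho(H)$ preserves $\fu$, and that $\log g$ and its
conjugates under $\rho(h_1)$ and $\rho(h_2)$ span $3^n\fu/3^{n+1}\fu$. This is
the Frattini quotient of $U^{3^n}$.
\end{proof}

\begin{prop}\label{PH}
The map $\rho$ restricts to an isomorphism $H'\simeq U$, which carries
$N_n\cap H'$ onto $U^{3^n}$ for every $n\ge0$.
\end{prop}

\begin{proof}
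We use the identity $(g,h)=1+[g,h]g^{-1}h^{-1}$ in $\cA$. The group $H'$ is the
normal closure of $(h_1,h_2)$ in $H$, and $[q_1,q_2]=-(3+t_0)i$. Lemma \ref{Lc}
with $n=0$ gives $\rho(H')=U$. Since $H/H'\simeq\Z_3^2$, we get $\dim G\ge5$.
By Proposition \ref{Pd} we have $\dim G=5$, and $H'$ is torsion-free. The kernel
of $H'\to U$ has dimension $0$, so it is finite, and hence trivial.

Put $d_\nu=(x^{3^n},h_\nu)$ for $\nu=1,2$. The group $N_n/(N_n,H)$ is abelian
and generated by $d_1$ and $d_2$. Its image in $H/H'\simeq\Z_3^2$ has finite
index, with quotient $\Cl_3(K_n)$. So it injects into $H/H'$. This means that
$N_n\cap H'=(N_n,H)$, which is the normal closure in $H$ of the four commutators
$(d_\nu,h_\mu)$.

We have $[i,q_\nu]=\mp ij+t_0j=ij(\mp1-i)$. Hence
$\rho(d_\nu)\in1+3^nij\cA^\times$, and the pure part of $\rho(d_\nu)$ has the
form
$$ 3^n\big(\kappa_0\,ij+\kappa_1t_0\,j+\kappa_2(3+t_0)\,i\big),\qquad
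   \kappa_0\in\Z_3^\times,\quad\kappa_1,\kappa_2\in\Z_3. $$
By \eqref{br}, its bracket with $q_\mu=\frac12(\mp j+ij)$ is
$$ 3^n(3+t_0)\,i\,\big(\pm\kappa_0+\kappa_1t_0+\kappa_2\,j(\mp1-i)\big)
   \in3^{n+1}i\cA^\times. $$
Lemma \ref{Lc} therefore applies to the image of each $(d_\nu,h_\mu)$, and it
gives $\rho(N_n\cap H')=U^{3^n}$.
\end{proof}

\subsection{The Length of the Tower}

By \eqref{Hn} and Proposition \ref{PH},
$$ \Gal(K_n^\infty/K_n^1)\simeq H'/(N_n\cap H')\simeq U/U^{3^n}. $$
This group has order $3^{3n}$. Together with Lemma \ref{L3}, this proves that
the tower is finite, and that its degree is $3^{5n+4}$ for $n\ge1$.

Since $\Cl_3(K_n)\ne1$, the length is at least $1$. For $m\ge1$ it is at most
$m$ if and only if the $(m-1)$-st derived group of $U$ lies in $U^{3^n}$, that
is, if and only if $\fu^{(m-1)}\subseteq3^n\fu$. From \eqref{bu} and
$v_3(t_0)=2$ we get
$$ \fu^{(1)}=\la3^4\beta_1,\,3^3\beta_2,\,3\beta_3\ra,\qquad
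   \fu^{(2)}=3^8\fu. $$
By induction, $\fu^{(2l)}=3^{c_l}\fu$ and $\fu^{(2l+1)}=3^{2c_l}\fu^{(1)}$, where
$c_l=8(4^l-1)/3$. The largest $n$ with $\fu^{(m-1)}\subseteq3^n\fu$ is thus $c_l$
for $m=2l+1$, and $2c_l+1$ for $m=2l+2$. In both cases it equals $n_m$. Theorem
\ref{main} is proved.

\section{The Cyclic Fields of Conductor $721\cdot3^{n+1}$}

Unbounded lengths occur already among cyclic fields. For $n\ge1$ let $\theta_n$
be a character of order $3^n$ and conductor $3^{n+1}$. With $\chi$ and $\psi$ as
in the proof of Lemma \ref{Lh}, let $C_n$ be the imaginary cyclic field of
degree $2\cdot3^n$ belonging to $\chi\psi\theta_n$.

\begin{prop}
Let $m$ be least with $n\le n_m$. Then the $3$-class field tower of $C_n$ has
degree $3^{5n+5}$ over $C_n$, and its length is $m$ or $m+1$.
\end{prop}

\begin{proof}
The group $\Gal(K_n/\Q)\simeq(2,3,3^n)$ is the direct product of the inertia
groups at $103$, $7$ and $3$, and $\chi\psi\theta_n$ is injective on each
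factor. Hence $K_n/C_n$ is an unramified cyclic cubic extension, and
$C_n^\infty=K_n^\infty$. The group $\Gal(C_n^\infty/C_n)$ contains
$\Gal(K_n^\infty/K_n)$ as a normal subgroup of index $3$, so the assertion
follows from Theorem \ref{main}.
\end{proof}

\end{document}
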